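\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{definitions}[theorem]{Definitions}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\IA}{{\mathbb A}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IG}{{\mathbb G}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
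\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\oS}{{\overline S}}
\newcommand{\tS}{{\widetilde S}}
\newcommand{\tD}{{\widetilde D}}
\newcommand{\tO}{{\widetilde\cO}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Resolution except for prescribed singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If we resolve the singularities of a complex variety except for those in a
given class, new singularities may be forced to appear as limits. We determine
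the classes for which finitely many local models suffice, in each dimension, to
describe the result. They are the classes with finitely many members in each
dimension, each of which is, up to a smooth factor, a weighted cone with
reductive graded automorphism group and no vector field of negative weight. For
such a class, the models can be reached by a functorial sequence of ordinary
blowings-up with smooth centres. For any other class, they cannot be reached
even by arbitrary proper birational morphisms. In particular, an isolated
hypersurface singularity can be preserved in this sense if and only if it is
quasihomogeneous, and the singularities of images of stable maps can be
preserved throughout Mather's nice dimensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The idea behind this article is that the singularities which a partial
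desingularization has to leave behind are governed by the symmetries of the
singularities that it is asked to preserve. The idea works in two directions:
(1) If the symmetries include a sufficiently strong contraction, then the
limiting singularities can be reduced to finitely many normal forms, by smooth
blowings-up. (2) If they do not, then there are limits of unbounded complexity
that no birational morphism can simplify.

Koll\'ar \cite{Ko} asked what singularities have to be admitted if we resolve
without modifying normal crossings points. Bierstone and Milman \cite{BM} gave
the list for surfaces and, with Lairez \cite{BLM}, for threefolds. They asked
what happens in higher dimension, and whether it makes a difference to use
admissible blowings-up rather than arbitrary proper birational morphisms.
Following a suggestion of Thom, they also asked how the problem is related to
other classifications in singularity theory, such as that of stable mappings.

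\begin{examples}\label{ex:intro}
(1) The surface $z^2+u^\alpha y^2=0$ has normal crossings along the $u$-axis,
for $u\neq0$. Blowing up $(z=u=0)$ lowers $\alpha$ by $2$, so that the limit at
the origin can be reduced to a normal crossing or a pinch point. This is the
simplest case of the \emph{cleaning} of \cite{BM}. It works because rescaling
$y$ and $z$ together does not change the equation.

(2) The surface $y^5+z^5+u^\alpha y^3z^3=0$ likewise has the same singularity at
all nonzero points of the $u$-axis. Here blowing up the origin increases
$\alpha$, and there is no scaling symmetry with which to bring it down again.
\end{examples}

\begin{question}\label{qu:main}
For which classes of singularities $\cC$ can we resolve except for $\cC$, in
such a way that only finitely many local models are needed in each dimension?
\end{question}

\begin{definitions}\label{def:class}
We work over $\IC$. A \emph{variety} is a reduced separated scheme of finite
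type. A \emph{pair} $(Z,X)$ is a variety $Z$ with a closed subvariety $X$. It is
\emph{embedded, of dimension $n$}, if $Z$ is smooth of pure dimension $n$ and
$X$ is nowhere dense. The \emph{singularity} of a pair at a closed point $a$ is
the isomorphism class of $(\widehat\cO_{Z,a},\widehat\cI_{X,a})$. By Artin
approximation \cite{Ar}, two singularities agree if and only if the pairs have a
common \'etale neighbourhood.

A pair is \emph{modelled on} a pair $M$ if each of its singularities occurs on
$M$. Since $M$ need not be connected, it amounts to a finite list of normal
forms, together with their neighbouring singularities. We use the same language
for varieties, and for pairs with a divisor.

An \emph{open class} $\cC$ is a set of singularities of embedded pairs such
that:
\begin{enumerate}
\item $\cC$ contains those where $X$ is smooth or empty;
\item a singularity is in $\cC$ if and only if its product with $\IA^1$ is;
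\item for every embedded pair, the set $Z^\cC$ of points with singularity in
$\cC$ is open.
\end{enumerate}
\end{definitions}

\begin{definition}\label{def:pos}
A singularity $(\cO,I)$ is \emph{positive} if it is the completion of a
positively graded $\IC$-algebra and a homogeneous ideal, with a grading such
that
\begin{enumerate}
\item no nonzero derivation preserving $I$ has negative weight;
\item the group of graded automorphisms preserving $I$ is reductive.
\end{enumerate}
\end{definition}

A \emph{triple} $(Z,X,E)$ is an embedded pair together with an ordered simple
normal crossings (\emph{snc}) divisor $E$ containing no component of $X$. A
blowing-up of $Z$ is \emph{admissible} if its centre is smooth and snc with $E$.
(The centre need not lie in $X$.) We then replace $X$ by its strict transform,
and $E$ by its strict transform followed by the exceptional divisor. A sequence
of blowings-up is \emph{functorial} if it commutes with \'etale pull-back, up to
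omitting empty centres and empty components of $E$.

Our main theorem answers Question \ref{qu:main}.

\begin{theorem}\label{thm:main}
Let $\cC$ be an open class. The following are equivalent.
\begin{enumerate}
\item For every $n$, there is a pair $M$ with the following property. Every
embedded pair $(Z,X)$ of dimension $n$ admits a proper birational morphism
$Z'\to Z$, which is an isomorphism over $Z^\cC$, such that $(Z',X')$ is modelled
on $M$. Here $X'$ is the strict transform, and $Z'$ may be singular.
\item For every $n$, there is a triple $M$ such that every triple
$(Z,X,\emptyset)$ of dimension $n$ is transformed to a triple modelled on $M$, by
a finite functorial sequence of admissible blowings-up with centres over
$Z\setminus Z^\cC$.
\item $\cC$ has finitely many members in each dimension, and each is the product
of a positive singularity and an affine space.
\end{enumerate}
Suppose that the singular members of $\cC$ are hypersurfaces. For a variety $X$,
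let $X^\cC$ be the set of points at which $X$ is isomorphic to a hypersurface in
$\cC$. Then the conditions above are also equivalent to:
\begin{enumerate}
\item[(4)] For every $n$, there is a variety $M$ such that every variety $X$ of
pure dimension $n$ admits a proper birational morphism $X'\to X$, which is an
isomorphism over $X^\cC$, with $X'$ modelled on $M$.
\end{enumerate}
\end{theorem}

We say that $\cC$ is \emph{tame} if it satisfies these conditions.

\begin{remarks}
(1) As far as finiteness is concerned, it therefore makes no difference whether
we use admissible blowings-up or arbitrary modifications, nor whether we ask for
functoriality. It also follows that open subclasses and finite unions of tame
classes are tame.

(2) The theorem does not identify a smallest list of models. Nor does it say
that the new singularities can themselves be preserved, as in
\cite[Question 1.12]{BM}.
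\end{remarks}

\subsection{Tame classes}\label{subsec:tame}
The assertions of this subsection are proved in Section \ref{sec:stable}. Normal
crossings form a tame class. So does any finite set of hyperplane arrangements,
together with their localizations and products with affine spaces.

\begin{corollary}\label{cor:isol}
Consider a finite set of isolated hypersurface singularities. The smallest open
class containing them is tame if and only if they are all quasihomogeneous.
\end{corollary}

For example, we can resolve except for the $ADE$ singularities of Milnor number
$\leq\mu$, but the singularity of Example \ref{ex:intro}(2) lies in no tame
class. For nonisolated singularities, homogeneity is not enough.

\begin{example}\label{ex:conics}
The surface $(xz-y^2)^2=z^4$ is quasihomogeneous at every point, and has only
finitely many singularities up to isomorphism. Nevertheless, its singularity at
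the origin lies in no tame class.
\end{example}

Let $\cT_n$ be the open class formed by the images of stable multigerms from
$\IC^n$ to $\IC^{n+1}$, up to smooth factors. The singular members of $\cT_2$
are the double and triple normal crossings and the pinch point. Mather's
\emph{nice dimensions} here are $n\leq14$; in this range, $\cT_n$ contains all
singularities of generic projections of smooth projective $n$-folds to
$\IP^{n+1}$ \cite{Ma1, Ma2}.

\begin{theorem}\label{thm:stable}
The class $\cT_n$ is tame for all $n\leq14$. It is not tame for $n\geq16$.
\end{theorem}

We have not examined the boundary case $n=15$.

\subsection{Earlier work}
Previous results mostly concern normal crossings. Belotto da Silva, Bierstone
and Ronzon Lavie \cite{BBR} extended the results of \cite{BM, BLM} to varieties
of dimension four. In arbitrary dimension, Belotto da Silva and Bierstone
\cite{BB} prove a partial desingularization theorem using group-circulant normal
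forms and weighted blowings-up. W{\l}odarczyk \cite{Wl}, Abramovich and Temkin
\cite{AT}, and Belotto da Silva, Bernard and Bierstone \cite{BBB} resolve except
for normal crossings by means of stacks. Moreover, \cite{AT} gives a sufficient
condition, in terms of a desingularization invariant, for a class to be preserved
by a stack-theoretic resolution. Theorem \ref{thm:main} treats all open classes,
gives a condition that is also necessary, and uses only ordinary blowings-up.

\subsection{Outline of the proof}
Suppose that $X$ has a positive transverse singularity $Y$ along a stratum $S$.
The weights of $Y$ define a canonical filtration along $S$ (Section
\ref{sec:sym}). By blowing up at the boundary of $S$, we can rescale the normal
directions according to these weights, until $X$ becomes locally isomorphic to
its weighted normal cone. The latter is given by a torsor under a reductive
group. This torsor extends across the boundary after taking roots of an order
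that depends only on $Y$, and a last rescaling leaves only the fractional parts
of the exponents. The process (Section \ref{sec:clean}) is modelled on the
cleaning of \cite{BM}, and the resulting normal forms generalize those of
\cite{BB}. The bound on the order of the roots comes from Kirwan's partial
desingularization \cite{Ki}; for a related use of the latter to compactify maps
to quotient stacks, see \cite{DI}.

Conversely, failure of positivity gives a linear relation among the weights of
the coordinates and of certain nilpotent vector fields. We use these vector
fields to twist $Y$ by a cohomology class $\eta$ with a pole of order $N$. The
relation implies that a power of $d\eta$ is insensitive to every possible
rescaling. Its pole can then be bounded in terms of the local models, which is
absurd for large $N$ (Section \ref{sec:nec}). The argument was suggested by the
Godbillon--Vey class.

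\section{Symmetries and strata}\label{sec:sym}

\subsection{The automorphism group}\label{subsec:aut}
Let $(\cO,I)$ be the singularity of a pair, with maximal ideal $\fm$. Let $G$ be
its group of automorphisms, and $\fg$ the $\cO$-module of derivations that
preserve $I$. We say that $(\cO,I)$ has \emph{no smooth factor} if
$\fg(\fm)\subset\fm$. By the lemma of Zariski--Nagata--Lipman, every singularity
is the product of an affine space and a singularity with no smooth factor. A
positive singularity has no smooth factor.

We recall some standard facts (cf.\ \cite{HM}). The automorphisms of
$\cO/\fm^{l+1}$ preserving the image of $I$ form an algebraic group $\Gamma_l$.
For fixed $k$, the images of the $\Gamma_l$ in $\Gamma_k$ stabilize to an
algebraic group $G_k$, which is the image of $G$. We have $G=\varprojlim G_k$,
and $\varprojlim\Lie G_k$ consists of the elements of $\fg$ that preserve $\fm$.
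The kernel of $G_k\to G_1$ is unipotent. Hence there is a Levi decomposition
$G=L\ltimes G^u$, where $G^u$ is prounipotent and $L$ is reductive (perhaps
disconnected), and $L$ can be chosen to contain any given reductive subgroup.

\begin{lemma}\label{lem:grading}
The grading of a positive singularity can be chosen so that $L$ is the group of
graded automorphisms and $\Lie G^u$ has positive weights. Then $G$ preserves the
filtration by weight, and acts on the associated graded ring through $L$.
\end{lemma}

\begin{proof}
Let $\lambda:\IG_m\to G$ give a grading as in Definition \ref{def:pos}. Then
$\Lie G^u=\fg_{>0}$, and we can choose $L$ so that $\Lie L=\fg_0$. Thus
$\lambda$ is central in the identity component $L^\circ$. Its finitely many
$L$-conjugates commute, and all have positive weights on $\fm/\fm^2$ and on
$\Lie G^u$. Replace $\lambda$ by their product, which is central in $L$.
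\end{proof}

\begin{lemma}\label{lem:hyp}
Let $h\in\IC[\![y]\!]$ have order $\geq2$. If the ring $\IC[\![y]\!]/(h)$ is a
positive singularity, then so is the embedded singularity
$(\IC[\![y]\!],(h))$.
\end{lemma}

\begin{proof}
We can take the $y_j$ and $h$ homogeneous, of weights $w_j$ and $d$. Each $y_j$
occurs in $h$, since $\partial/\partial y_j$ has negative weight; so $d>w_j$.
The graded automorphism groups are therefore the same. The modules of
derivations differ by the multiples of the $h\,\partial/\partial y_j$, which
have positive weight.
\end{proof}

\subsection{The filtration along a stratum}\label{subsec:filt}
For each positive embedded singularity, we fix once and for all a grading as in
Lemma \ref{lem:grading}. Linearizing $L$, we represent the singularity by an
$L$-invariant cone $Y\subset\IA^m=\Spec\Sym V$. Here $V=\bigoplus V_w$ has a
basis of coordinates $y_j$ of weights $w_j\geq1$.

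The \emph{$Y$-stratum} $S$ of an embedded pair of dimension $n=r+m$ is the set
of points where the singularity is that of $\IA^r\times(\IA^m,Y)$ at $0$. In
this product, with coordinates $(s,y)$, the vector fields tangent to
$\IA^r\times Y$ span a space of dimension $r$ at points of $\IA^r\times0$. They
span a larger space elsewhere, because of the Euler field. Therefore $S$ is
given \'etale locally by $(y=0)$; it is smooth and locally closed. Moreover,
near a point of $S$, any other stratum has dimension $>r$.

\begin{lemma}\label{lem:filt}
Let $F_w\subset\IC[\![s,y]\!]$ be the ideal generated by the monomials in $y$ of
weight $\geq w$. An automorphism $\varphi$ preserving the ideal of
$\IA^r\times Y$ preserves each $F_w$. It acts on
$\bigoplus F_w/F_{w+1}=\IC[\![s]\!]\otimes\Sym V$ by an automorphism of
$\IC[\![s]\!]$ composed with an element of $L(\IC[\![s]\!])$.
\end{lemma}

\begin{proof}
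The ideal $F_1$ is generated by the minors of order $r+1$ of the tangent vector
fields, so it is preserved. Hence $(s,y)\mapsto(\varphi(s),y)$ is an
automorphism, and it has the required properties. We can therefore assume that
$\varphi(s)=s$. Then $\varphi$ gives a $\IC[\![s]\!]$-point of every $\Gamma_l$,
hence of every $G_k$, and Lemma \ref{lem:grading} applies.
\end{proof}

Let $U$ be an open set in which $S$ is closed. By \'etale descent, we get ideals
$\cF_w\subset\cO_U$ with $\cF_1=\cI_S$, an $L$-torsor $P$ on $S$, and a graded
vector bundle $\cV=P\times^LV$, such that
\begin{equation}\label{eq:gr}
\bigoplus_{w\geq0}\cF_w/\cF_{w+1}=\Sym\cV .
\end{equation}
The initial ideal of $\cI_X$ in \eqref{eq:gr} is $P\times^LI_Y$. The $\cF_w$
induce a filtration of the conormal bundle of $S$, whose graded bundle is $\cV$.

\subsection{Desingularization}\label{subsec:desing}
Let $Z$ be smooth, with an ordered snc divisor $E$. We use the following two
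results. In each, the sequence of blowings-up is admissible and functorial.

\smallskip\noindent
(D1) An ideal that vanishes on no component of $Z$ can be transformed to a
monomial in the components of the divisor, using centres over its zero set
\cite{BMinv, BMfunct}.

\smallskip\noindent
(D2) A closed subvariety $C$ with no component in $E$ can be made smooth and
transverse to the divisor. The centres lie in the strict transforms of $C$, over
the set where $C$ is singular or not transverse to $E$.

\smallskip
For (D2), one first makes $C$ smooth using centres in its singular locus
\cite{BMinv, BMfunct}. One then applies the theorem of Bierstone and Vera Pacheco
\cite[\S1]{BV} on desingularization of $(C,E)$ preserving the stable-snc points;
for smooth $C$, these are the points of transversality. (See also \cite{Te}, for
the same statement without admissibility of the intermediate centres.)

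\begin{lemma}\label{lem:extend}
Let $Z^\circ\subset Z$ be open. A modification of $Z^\circ$ by admissible
blowings-up with centres in the divisor extends to a modification of $Z$ of the
same kind. The extension is functorial in $(Z,E)$, $Z^\circ$ and the given
sequence.
\end{lemma}

\begin{proof}
It is enough to treat one centre. Divide it into disjoint parts $C_J$, according
to the set $J$ of components of $E$ containing a given connected component, and
take the parts in lexicographic order. Apply (D2) to the closure of $C_J$ in
$\bigcap_{i\in J}E_i$, with the divisor induced by the other components. The
centres are admissible in $Z$ and lie over $Z\setminus Z^\circ$. Then blow up
the strict transform of this closure.
\end{proof}

\section{Cleaning along a stratum}\label{sec:clean}

Fix a positive cone $Y\subset\IA^m$, $m\geq1$, as in \S\ref{subsec:filt}. Let
$b\geq1$ and $0\leq e\leq r$. Consider a homomorphism $\rho:\mu_b^e\to L$, where
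$\mu_b^e$ acts in the usual way on $s_1^{1/b},\dots,s_e^{1/b}$. Choose a
homogeneous eigenbasis $y_j$ of $V$. There is a unique
$\beta_j\in\frac1b\IZ^e\cap[0,1)^e$ such that $s^{\beta_j}y_j$ is invariant. Let
$Y_\rho\subset\IA^r\times\IA^m$ be the closure of
\begin{equation}\label{eq:normal}
\left\{(s,z):\ s_1\cdots s_e\neq0,\ \
(s^{-\beta_1}z_1,\dots,s^{-\beta_m}z_m)\in Y\right\}.
\end{equation}
The condition is independent of the choice of roots. A finite group has only
finitely many homomorphisms to $L$, up to conjugacy. So, for given $b$ and $r$,
we obtain finitely many \emph{normal forms}
$(\IA^{r+m},Y_\rho,(s_1\cdots s_e=0))$. For example, $Y=(y_1^2=y_2^2)$ and
$\beta=(0,1/2)$ give the pinch point.

\begin{proposition}\label{prop:clean}
There is an integer $b$, depending only on $Y$, with the following property. Let
$(Z,X,E)$ be a triple such that the $Y$-stratum $S$ of $U=Z\setminus E$ is closed
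in $U$. Then there is a functorial sequence of admissible blowings-up, with
centres in the divisor, after which the triple has one of the normal forms
\eqref{eq:normal} at every point of the closure $\oS$.
\end{proposition}

The proof occupies \S\S\ref{subsec:steps}--\ref{subsec:last}. We keep the same
notation after each blowing-up; $U$ and $S$ never change.

\subsection{Steps}\label{subsec:steps}
By (D2), we can assume that $\oS$ is smooth and transverse to $E$. Set
$D=E\cap\oS$. Let $C\subset D$ be smooth and snc with $E$. The \emph{ordinary
step} with centre $C$ is the blowing-up of $Z$ along $C$. \emph{Weighted steps}
will be defined in \S\ref{subsec:euler}. A step of either kind induces the
blowing-up of $C$ on $\oS$, and keeps $\oS$ transverse to $E$. If $F$ is a union
of irreducible components of $D$, a \emph{round along $F$} consists of one step
along each of them, in the order given by $E$. It does not change $\oS$.

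\begin{lemma}\label{lem:section}
Let $\cE$ be a vector bundle on $\oS$. A line subbundle of $\cE|_S$ extends to a
line subbundle of the pull-back of $\cE$, after a functorial sequence of steps.
\end{lemma}

\begin{proof}
Its saturation $\cL\subset\cE$ is reflexive of rank one, so invertible. Apply
(D1) on $(\oS,D)$ to the image of $\cL\otimes\cE^\vee\to\cO_\oS$, and make a
step along each centre.
\end{proof}

\begin{lemma}\label{lem:iterate}
Fix one kind of step. Let {\rm(P)} be an open, \'etale local condition on points
of $\oS$, which holds on $S$. Assume that:
\begin{enumerate}
\item if {\rm(P)} holds at a point, then after a step it holds at all points of
$\oS$ above it;
\item if {\rm(P)} holds outside a union $F$ of components of $D$, then it holds
everywhere after sufficiently many rounds along $F$.
\end{enumerate}
Then {\rm(P)} holds everywhere after a functorial sequence of steps.
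\end{lemma}

\begin{proof}
Let $\oS_0$ be the initial $\oS$. Let $T\subset\oS_0$ be the image of the closed
set where (P) currently fails. If $T\neq\emptyset$, pull back the ideal of $T$
to $\oS$, divide by its monomial part, and principalize the quotient by (D1),
making a step along each centre. The inverse image $F$ of $T$ is then a union of
components of $D$. Make one round along $F$, recompute $T$, and repeat.

The sets $T$ decrease, by (1). If they stabilized at a nonempty set, then the
process would eventually consist only of rounds along a fixed $F$, contradicting
(2). Each iteration commutes with \'etale pull-back.
\end{proof}

\subsection{Adapted coordinates}\label{subsec:adapted}
Extend $\cF_w$ to the ideal of all functions on $Z$ whose restrictions to $U$ lie
in $\cF_w$. Let $\cK_w\subset\cF_w$ be the ideal of functions $g$ whose class
$[g]$ in \eqref{eq:gr} lies in $\cV_w$. Regular parameters $(s,z)$ at a point of
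$\oS$ are \emph{adapted coordinates} if $E=(s_1\cdots s_e=0)$ and
$z_j\in\cK_{w_j}$ for all $j$. The $[z_j]$ then form a basis of $\cV$ over $S$.
It follows that the monomials in $z$ of weight $\geq w$ generate $\cF_w$ on $U$,
near the point. They also generate it on $Z$, since the ideal they generate is
saturated with respect to $s_1\cdots s_e$.

We first arrange that adapted coordinates exist everywhere on $\oS$. Let $\cN$
be the conormal bundle of $\oS$, and let $\cN_w$ be the saturation of the image
of $\cF_w$. An ordinary step replaces $\cN$ by its pull-back, twisted by a line
bundle. By Lemma \ref{lem:section}, applied to exterior powers, we can assume
that the $\cN_w$ are subbundles. Adapted coordinates then exist at any point
where the following holds:
\begin{itemize}
\item[(A)] the maps $\cK_w\to\cN_w$ are surjective.
\end{itemize}
This is an open condition, true on $S$, and is preserved by ordinary steps
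(divide the $z_j$ by an equation of the exceptional divisor). Suppose it holds
outside $F$. Let $f$ be the product of local equations of the components of $E$
that cut out $F$. Some power $f^k$ kills the cokernels. So, if $z$ lifts a
generator of $\cN_w$, there is $g=f^kz+h\in\cK_w$ with $h\in\cI_\oS^2$. After
$k$ rounds, $g/f^{2k}$ is regular, lies in $\cK_w$, and has the same class as
$z/f^k$ in the new conormal bundle. By Lemma \ref{lem:iterate}, we can assume
(A) everywhere.

The graded bundle $\cV^0=\bigoplus\cN_w/\cN_{w+1}$ now extends $\cV$. Every
local homogeneous basis of $\cV^0$ is of the form $[z_j]$, for some adapted
coordinates.

\subsection{The Euler field}\label{subsec:euler}

\begin{lemma}\label{lem:toric}
Let $C\subset D$ be a connected smooth closed subvariety, and let $\nu$ be a
valuation with centre $C$ on $Z$. Suppose that, at each point of $C$, there are
adapted coordinates in which $C=(z=0,\ s_i=0,\ i\in J)$ and $\nu$ is the
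monomial valuation with $\nu(s_i)=1$, $i\in J$, and integer values
$\nu(z_j)=a_j\geq1$. Blow up the centre of $\nu$ repeatedly, until it is a
divisor. These blowings-up are admissible, and induce the blowing-up of $C$ on
$\oS$. The new $\oS$ is covered by charts with adapted coordinates
$$
u=s_{i_0},\quad s_i/u\ \ (i\in J\setminus\{i_0\}),\quad s_i\ \ (i\notin J),
\quad z_j/u^{a_j},
$$
where $i_0\in J$.
\end{lemma}

\begin{proof}
All centres lie over $C$. Over a coordinate neighbourhood, the sequence is pulled
back from a toric one; its centres are orbit closures, so they are smooth and snc
with the divisor. The first centre is $C$. In the chart $u=s_{i_0}$, the centre
after $k$ blowings-up is given by $u=0$ and $z_j/u^k=0$ for all $j$ with
$a_j>k$. It meets $\oS$ in the divisor $(u=0)$.
\end{proof}

The \emph{weighted step} with centre $C$ is this sequence with $a_j=w_j$, made
simultaneously for all connected components of $C$. The valuation is independent
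of the coordinates, since its ideals are $\sum_k\cI_C^k\cF_{t-k}$. Weighted steps
preserve (A). Consider the condition:
\begin{itemize}
\item[(B)] there is a local vector field $\ep$, tangent to $X$ and $E$, such that
$\ep(g)-wg\in\cF_{w+1}$ for all $w\geq0$ and $g\in\cF_w$.
\end{itemize}
To study it, consider the pairs $(\delta,q)$, where $\delta$ is tangent to $X$
and $E$, $q$ is a function, and
\begin{equation}\label{eq:euler}
\delta(s_i)\in\cF_1,\qquad \delta(z_j)-w_jqz_j\in\cF_{w_j+1}.
\end{equation}
This says that $\delta$ acts on the graded ring as $q$ times the Euler
derivation, so it does not depend on the adapted coordinates. The $q|_\oS$ form a
coherent ideal, and (B) says that it is the unit ideal. Thus (B) is open, \'etale
local and true on $S$. Note that $\delta(s_i)/s_i\in\cF_1$ for $i\leq e$.

In a chart of a weighted step, $\cF_w$ pulls back into $u^w\cF'_w$, where the
prime refers to the new variety. So $\ep(u)/u\in\cF_1'$, and the quotient rule
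shows that $\ep$ satisfies (B) in the new coordinates. Now suppose that (B) holds
outside $F=(f=0)$. Then \eqref{eq:euler} can be solved locally with $q=f^k$.
After $k$ rounds along $F$, we have $z_j'=z_j/f^{kw_j}$, and $\cF_w$ pulls back
into $f^{kw}\cF_w'$. Therefore $\ep=\delta/f^k$ satisfies $\ep(s_i)\in\cF_1'$
for all $i$, $\ep(s_i)/s_i\in\cF'_1$ for $i\leq e$, and
$$
\ep(z_j')-w_jz_j'=\frac{\delta(z_j)-w_jf^kz_j}{f^{k(w_j+1)}}
-kw_jz_j'\frac{\ep(f)}f\in\cF'_{w_j+1}.
$$
By Lemma \ref{lem:iterate}, we can assume (B) everywhere.

\subsection{Extending the torsor}\label{subsec:torsor}
Let $H=\prod_w\GL(V_w)\supset L$. Choose a smooth projective
$H\times H$-equivariant compactification $\overline H$ whose boundary is the
support of an effective ample divisor, and on which all the maps
\begin{equation}\label{eq:minors}
H\to\IP\bigl(\End\textstyle\bigwedge^kV_w\bigr)
\end{equation}
extend to morphisms. (Take the projective closure of
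$\{(h,h^{-1})\}\subset\End V\oplus\End V$, and blow up equivariantly in the
boundary.) For the right action of $L$, linearized by this divisor, the points of
$H$ are stable.

Kirwan's theorem \cite{Ki} gives a canonical smooth equivariant birational model
$W\to\overline H$, isomorphic to $\overline H$ over the stable locus, on which
$L^\circ$ acts properly with a projective geometric quotient. Since it is
canonical, $H\times L$ acts on $W$. The normal projective variety $W/L$ contains
$H/L$ as an open subset, and embeds equivariantly in the projective space of a
representation of $H$. Let $b$ be a common multiple of the orders of the
stabilizers in $L$ of the points of $W$. These choices are made once, in terms of
$Y$ alone.

The torsor $P$ is a reduction to $L$ of the bundle of graded frames of
$\cV^0|_S$. It gives a section over $S$ of the associated bundle with fibre
$W/L$. By Lemma \ref{lem:section}, using weighted steps, we can assume that this
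section extends to $\oS$. Indeed, a weighted step changes the frame $[z_j]$ to
$u^{-w_j}[z_j]$. This is a change by an element of $L$ that is central in $H$, so
it does not affect the local map to $H/L$.

Let $\cO^h$ be the henselian local ring of $\oS$ at a point, and put
$\tO=\cO^h[s_1^{1/b},\dots,s_e^{1/b}]$ and $\Gamma=\mu_b^e$. In a frame of
$\cV^0$, the section is a morphism $\Spec\cO^h\to W/L$. It lifts to a morphism
$$
p:\Spec\tO\to W .
$$
To see this, use Luna's slice theorem: $W/L$ is \'etale locally $W_1/K$, where
$W_1$ is a slice and $K$ is a stabilizer. The finite morphism $W_1\to W_1/K$
pulls back to a $K$-torsor off $D$. By Abhyankar's lemma, this torsor has a
section over $\tO$ off $D$, and the section extends because $\tO$ is normal.

Off $D$, $p$ is a section of $P$; i.e., a frame $p(y_j)$ of $\cV$. Two lifts
differ by a map to $L$ defined off $D$. This map extends to $\tO$, since
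$W\times L\to W\times W$ is finite. So the $\tO$-module $\widetilde\cV$ spanned
by the $p(y_j)$ is independent of $p$, and is $\Gamma$-stable. The free modules
$\widetilde\cV^\Gamma$ therefore descend to a graded vector bundle $\cV^1$ on
$\oS$, which extends $\cV$ and commutes with \'etale pull-back.

\begin{lemma}\label{lem:lattice}
At each point of $\oS$:
\begin{enumerate}
\item after completion, there are $\rho:\Gamma\to L$ and a homogeneous basis
$v_j$ of $\cV^1$ such that $y_j\mapsto s^{-\beta_j}v_j$ is a section of $P$ off
$D$, in the notation of \eqref{eq:normal};
\item there are adapted coordinates and $c_j\in\IZ^e$ such that the
$s^{-c_j}[z_j]$ form a basis of $\cV^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over the completion. For $\gamma\in\Gamma$, we have
$\gamma^*p=p\,\ell_\gamma$, where $\ell$ is a cocycle in $L(\tO)$. Let $\rho$ be
its value at the closed point. Since $H^1(\Gamma,\cdot)$ vanishes on complex
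vector spaces, we can change $p$, order by order, so that $\ell=\rho$. Then
$v_j=s^{\beta_j}p(y_j)$ gives (1).

For (2), write the $p(y_j)$ of a given weight as the columns of a matrix, in a
basis of $\cV^0$. Each column is an eigenvector of $\Gamma$. Since $p$ composed
with \eqref{eq:minors} is a morphism, the fractional ideal of minors of each
order is principal; it is monomial because the matrix is invertible off $D$. So
some entry is a monomial times a unit, and divides all the others. Clear its
column by row operations. The multipliers are $\Gamma$-invariant, so this is a
change of basis of $\cV^0$. Clear its row by column operations, which preserve
$\widetilde\cV$ and keep the columns eigenvectors. The remaining block has the
same properties.

By induction, $\widetilde\cV$ has a basis $s^{-\gamma_j}e_j$, where the $e_j$
are a homogeneous basis of $\cV^0$ and $\gamma_j\in\frac1b\IZ^e$. Then the
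$s^{-c_j}e_j$, with $c_j=\lfloor\gamma_j\rfloor$, are a basis of $\cV^1$.
Finally, approximate each $e_j$ by a regular section of
$\cV^0_{w_j}\cap s^{c_j}\cV^1_{w_j}$, use Nakayama's lemma, and lift to adapted
coordinates.
\end{proof}

\subsection{The last rescaling}\label{subsec:last}
Let $D'$ be an irreducible component of $D$, given locally by $s_i=0$, and let
$c_{ij}$ be the $i$'th entry of $c_j$. The number $c=\max_j|c_{ij}|$ depends only
on $\cV^0$ and $\cV^1$ at the generic point of $D'$. Set
$$
\kappa_i=(c+1)(2+\max_j w_j),\qquad a_{ij}=c_{ij}+\kappa_iw_j\geq1,
$$
and let $\nu$ be the monomial valuation with $\nu(s_i)=1$ and $\nu(z_j)=a_{ij}$.
Since $a_{ik}\geq(\kappa_i-c)w_k$ for all $k$,
\begin{equation}\label{eq:ineq}
\nu(\cF_{w_j+1})\geq(\kappa_i-c)(w_j+1)\geq\kappa_iw_j+c .
\end{equation}

The valuation $\nu$ depends only on $D'$. For let $\tilde z_j,\tilde c_j$ be
another choice as in Lemma \ref{lem:lattice}(2), giving $\tilde\nu$. At the
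generic point of $D'$, $\tilde z_j$ is congruent modulo $\cF_{w_j+1}$ to a
combination of the $z_k$ of weight $w_j$, in which the coefficient of $z_k$ is
regular and has order $\geq\tilde c_{ij}-c_{ik}$ in $s_i$. By \eqref{eq:ineq},
$\nu(\tilde z_j)\geq\tilde\nu(\tilde z_j)$. Hence $\nu\geq\tilde\nu$ on the local
ring, and equality follows by symmetry.

Apply Lemma \ref{lem:toric} to these valuations, in the order given by $E$. Then
$\oS$ is unchanged, and the $z_j'=z_j/s^{c_j+w_j\kappa}$ are adapted coordinates,
where $\kappa=(\kappa_i)$. Condition (B) persists, by \eqref{eq:ineq} and the
quotient rule. The new $\cV^0$ is obtained from $\cV^1$ by multiplying its part
of weight $w$ by $s^{-w\kappa}$. This is the action of an element of $L$. So
Lemma \ref{lem:lattice}(1) now holds with $\cV^0$ in place of $\cV^1$.

Finally, pass to the complete local ring of $Z$ at a point of $\oS$. By (B),
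$\ep$ acts on $\cF_w/\cF_{w+1}$ as multiplication by $w$. The ring is therefore
the product of the eigenspaces of $\ep$, and is identified with the completion of
$\Sym\cV^0$. The ideals of $X$ and of the components of $E$ are $\ep$-stable, so
they are identified with their initial ideals. Using the $v_j$ as coordinates, we
see that $E=(s_1\cdots s_e=0)$ and that $X$ agrees with \eqref{eq:normal} off
$E$. Since $X$ has no component in $E$, it coincides with $Y_\rho$. This proves
Proposition \ref{prop:clean}.\qed

\subsection{Sufficiency in Theorem \ref{thm:main}}

\begin{proof}[Proof of $(3)\Rightarrow(2)$]
Apply (D1) to the ideal of $Z\setminus Z^\cC$. We get a triple with
$U=Z\setminus E=Z^\cC$. Let $Y_1,\dots,Y_t$ be the nonempty positive cones that
give the members of $\cC$ of dimension $n$, ordered so that the dimensions of
their strata $S_i\subset U$ do not decrease. Then $S_1\cup\dots\cup S_i$ is
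closed in $U$. Let $\Sigma_i$ denote its closure in the current $Z$.

Suppose that a functorial sequence of blowings-up has made every triple of
dimension $n$ modelled, at the points of $\Sigma_{i-1}$, on a fixed triple
$M_{i-1}$. Apply Proposition \ref{prop:clean} to $S_i$ in
$Z^\circ=Z\setminus\Sigma_{i-1}$, and extend to $Z$ by Lemma \ref{lem:extend}.
This operation $\Phi$ is functorial on all triples whose singularities off $E$
belong to $\cC$.

We can assume that $M_{i-1}$ is itself such a triple, by shrinking it to the
union of the images of the \'etale neighbourhoods that occur. We can also assume
that it includes all orderings of its divisor. Then, at points lying over
$\Sigma_{i-1}$, the new triple is modelled on $\Phi(M_{i-1})$, by functoriality.
At the other points of the new $\Sigma_i$, it has one of the normal forms
\eqref{eq:normal} for $Y_i$. Let $M_i$ be the disjoint union of these and
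$\Phi(M_{i-1})$.

At the end, $\Sigma_t=X$. Off $X$, there is only an snc divisor.
\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(1)$ and $(2)\Rightarrow(4)$]
The first is trivial. For the second, the desingularization algorithm based on
the Hilbert--Samuel function removes all non-hypersurface points of $X$ without
modifying the others \cite[Remarks 1.9(2)]{BM}. Then $X$ is locally a
hypersurface in a smooth variety, and we apply (2). Any two such embeddings are
\'etale locally equivalent. By functoriality, the strict transforms glue to a
proper birational morphism $X'\to X$.
\end{proof}

\section{Limits that cannot be cleaned}\label{sec:nec}

\begin{proposition}\label{prop:nec}
Let $(A,Y)$ be a pair of pure dimension whose singularity $(\cO,I)$ at a point
$0$ has no smooth factor and is not positive. Then there are an integer $r$,
pairs $(Z_N,X_N)$, $N\geq1$, and dense open sets $Z_N^0\subset Z_N$ modelled on
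$\IA^r\times(A,Y)$, with the following property. For any pair $M$ and all large
$N$, there is no proper birational morphism $Z'\to Z_N$ which is an isomorphism
over $Z^0_N$ and for which $(Z',X')$ is modelled on $M$. If $A$ is smooth, we can
take $Z_N$ smooth.
\end{proposition}

\begin{proof}[Proof of $(1)\Rightarrow(3)$ and $(4)\Rightarrow(3)$ in Theorem
\ref{thm:main}]
Represent a member of $\cC$ with no smooth factor by an embedded pair $(A,Y)$
with $A=A^\cC$. If (1) holds, the proposition shows that it is positive. If (4)
holds and $Y$ is singular, apply the proposition to $(Y,\emptyset)$ and use Lemma
\ref{lem:hyp}.

Every singular member of $\cC$ of a given dimension occurs on $M$, since it is
preserved. So they all occur on finitely many embedded pairs with $Z=Z^\cC$. On
such a pair, the points where the vector fields tangent to $X$ span a space of
given dimension form a locally closed set. The singularity is locally constant on
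this set, by \S\ref{subsec:filt}. Hence only finitely many singularities occur.
\end{proof}

The rest of this section is the proof of Proposition \ref{prop:nec}.

\subsection{A relation among the weights}
We use the notation of \S\ref{subsec:aut}. Let $T\subset B_L\subset L^\circ$ be
a maximal torus and a Borel subgroup. Let $\fn\subset\fg$ be the Lie algebra of
the unipotent radical of $B_L\ltimes G^u$. The submodule $\fm\fg$ is an ideal of
$\fg$ contained in $\Lie G^u$. By the Artin--Rees lemma, it contains all
derivations that act trivially on $\cO/\fm^{k+1}$, for some $k\geq1$ which we now
fix. So $\fn/\fm\fg$ is a finite-dimensional nilpotent Lie algebra.

Let $\psi_j$ be the weights of $T$ on $\fm/\fm^2$, and let $\chi_i$ be the
distinct weights of $T$ on $\fn/([\fn,\fn]+\fm\fg)$.

\begin{lemma}\label{lem:relation}
There is a nontrivial relation
\begin{equation}\label{eq:relation}
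\sum_{i\in J}a_i\chi_i+\sum_jb_j\psi_j=0
\end{equation}
with integers $a_i>0$, $b_j\geq0$, such that either $J=\emptyset$, or there is a
cocharacter $\lambda$ of $T$ with $\psi_j(\lambda)>0$ for all $j$ and
$\chi_i(\lambda)\leq0$ for all $i\in J$.
\end{lemma}

\begin{proof}
If there is no relation, then some cocharacter is positive on all $\psi_j$ and
$\chi_i$. It has positive weights on $\fn/\fm\fg$, by nilpotence, hence on the
$L^\circ$-modules $\Lie G^u/\fm\fg$ and $\fm/\fm^2$. The same is true of the sum
of its conjugates under the Weyl group, which is central in $L^\circ$. For the
grading given by this sum, $\fg$ is generated in weights $\geq0$, and
$\fg_0=\Lie L$. So $(\cO,I)$ is positive, contrary to hypothesis.

Choose a relation with $J$ minimal. Suppose that $J\neq\emptyset$ and that
$\lambda$ does not exist. By Motzkin's transposition theorem,
$\sum b_j'\psi_j-\sum_{i\in J}a_i'\chi_i=0$, with nonnegative rational
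coefficients and some $b_j'>0$. If all $a_i'=0$, this is a relation with $J$
empty. Otherwise, adding a suitable positive multiple of it to
\eqref{eq:relation} makes $J$ smaller. Both are contradictions.
\end{proof}

For $i\in J$, choose $\delta_i\in\fn$ of weight $\chi_i$ and a linear form
$\xi_i$ on $\fn/([\fn,\fn]+\fm\fg)$, vanishing on the other weight spaces, with
$\xi_i(\delta_i)=1$. Put $\delta=\sum_{i\in J}\delta_i$, so that
$\xi_i(\delta)=1$ for every $i\in J$.

If $J\neq\emptyset$, then $\lambda$ grades $(\cO,I)$, and we replace $(A,Y)$ by
the corresponding affine cone. The latter is modelled on the original pair,
because of the $\IG_m$-action. The derivation $\delta$ preserves the
finite-dimensional space of functions of weight $\leq w$, for each $w$, and is
nilpotent on it since $\delta\in\fn$. So $\delta$ generates an algebraic action
of $\IG_a$ on $(A,Y)$, fixing $0$. In this case, put $a=\sum a_i$.

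If $J=\emptyset$, take $A$ affine, let $\IG_a$ act trivially, and put $a=1$.

In either case, choose regular functions $y_j$ on $A$, vanishing at $0$, whose
classes form a basis of $\fm/\fm^2$ with weights $\psi_j$, in which $\fn$ is
strictly triangular.

\subsection{The examples}
Let $\mathsf B$ be an abelian variety of dimension $a$, and let $e_1,\dots,e_a$
be a basis of $H^1(\mathsf B,\cO)$. Let $t_1,\dots,t_a$ be coordinates on
$\IA^a$, and set
$$
\oS=\mathsf B\times\IA^a,\quad u=t_1\cdots t_a,\quad D=(u=0),\quad
S=\oS\setminus D,\quad r=2a,
$$
$$
\eta=\sum_{l=1}^at_l^{-N}e_l\in H^1(S,\cO_S).
$$
Let $(Z^0,X^0)\to S$ be the bundle with fibre $(A,Y)$ associated with the
$\IG_a$-torsor $\eta$. We identify $S$ with the section given by $0$.

Cover $\oS$ by finitely many affine open sets, and trivialize the torsor on their
intersections with $S$. Choose a coherent $\cO_\oS$-module of functions on $Z^0$,
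vanishing on the section, which generates the algebra of $Z^0$ over $S$ and
contains all the functions $u^{-N}y_j$ given by these trivializations. Let $Z_N$
be the relative spectrum of the $\cO_\oS$-algebra that it generates, and let
$X_N$ be the closure of $X^0$. Then $Z_N^0=Z^0$ is the set $(u\neq0)$, and the
section extends to $\oS$. If $A$ is smooth, we can afterwards resolve $Z_N$
without modifying $Z^0$, so it is enough to prove the assertion for $Z_N$ as
defined.

Suppose that $Z'\to Z_N$ is proper and birational, an isomorphism over $Z^0$, and
that $(Z',X')$ is modelled on $M$. The closure $S'$ of $S$ in $Z'$ is proper and
birational over $\oS$. Below, $c$ denotes a positive integer that may be
increased finitely many times. It depends on $M$ and on the choices made for
$(\cO,I)$, \emph{but not on $N$ or $Z'$}.

\subsection{Frames}
Let $(\cO',I')=(\cO[\![s]\!],I[\![s]\!])$, where $s=(s_1,\dots,s_r)$, with
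maximal ideal $\fm'$. Put $R=\cO'/\fm'^{k+1}$, and let $G'\subset\GL(R)$ be the
image of the automorphism group of $(\cO',I')$. The Lie algebra of $G'$ is the
image of the derivations
\begin{equation}\label{eq:der}
\theta=\sum_lg_l\frac{\partial}{\partial s_l}+\sum_\gamma s^\gamma\theta_\gamma,
\qquad g_l\in\fm',\ \ \theta_\gamma\in\fg .
\end{equation}
The group $G'$ acts on $\fm/\fm^2\subset\fm'/\fm'^2$ and on the quotient. This
gives a surjection $G'^\circ\to G_1^\circ\times\GL_r$ with unipotent kernel. Let
$B'$ be the inverse image of the product of the Borel subgroup determined by
$B_L$ and the triangular group. It is a Borel subgroup of $G'$, with maximal
torus $T'=T\times\IG_m^r$; let $B'^u$ be its unipotent radical. We regard
$\chi_i$ and $\psi_j$ as characters of $T'$ trivial on $\IG_m^r$.

The map $\theta\mapsto\theta_0$ mod $\fm\fg$ is a homomorphism of Lie algebras,
and takes $\Lie B'^u$ into $\fn/\fm\fg$. So $\theta\mapsto\xi_i(\theta_0)$
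integrates to a homomorphism $\xi_i:B'^u\to\IG_a$, and
\begin{equation}\label{eq:equiv}
\xi_i(tnt^{-1})=\chi_i(t)\,\xi_i(n),\qquad t\in T'.
\end{equation}

For any pair, let $\Sigma$ be the set of points with singularity $(\cO',I')$. By
the theorem of Ephraim \cite{Ep}, in the algebraic form of Chiu and Hauser
\cite{CH}, the points of a scheme of finite type with a given complete local ring
form a smooth locally closed set, whose dimension is that of a maximal smooth
factor. Applied to $\Spec(\cO_Z\oplus\cO_X)$, where $\cO_X$ has square zero, this
shows that $\Sigma$ is smooth and locally closed, of dimension $r$.

Let $\cP$ be the coherent sheaf of $k$-jets of functions. Its restriction to
$\Sigma$ is a vector bundle. A \emph{frame} at $x\in\Sigma$ is an isomorphism
$R\to\cO_x/\fm_x^{k+1}$ induced by an isomorphism of singularities. The frames
form a $G'$-torsor on $\Sigma$, induced from the torsor of isomorphisms of
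$l$-jets, for large $l$. These constructions commute with \'etale morphisms.

On $Z^0$, the section $S$ is open in $\Sigma$. A local trivialization of $\eta$
gives a frame at each point $x\in S$, if we obtain the formal coordinates $s$ by
translation in the group $S$. Two such frames differ by
$\exp(\pm\eta_{\alpha\beta}(x+s)\delta)$, where $\eta_{\alpha\beta}$ is a cocycle
for $\eta$. We thus have a reduction $P^u$ of the torsor of frames on $S$ to
$B'^u$. \emph{For every $i\in J$, the image of $P^u$ under $\xi_i$ is the class
$\pm\eta$.}

\begin{lemma}\label{lem:frames}
There is a proper birational morphism $\tS\to S'$, which is an isomorphism over
$S$, with $\tS$ smooth and $\tD=\tS\setminus S$ snc, having the following
property. Let $\Lambda$ be the pull-back of $\cP_{Z'}$ to $\tS$, modulo torsion.
There are an \'etale covering $\{\tS_\alpha\}$ and sections $g_\alpha$ of the
$B'$-torsor $P^uT'$ over $\tS_\alpha\setminus\tD$, such that
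\begin{equation}\label{eq:bounded}
u^c\Lambda\subset g_\alpha(R\otimes\cO_{\tS_\alpha})\subset u^{-c}\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
We first work on $M$. Let $\overline\Sigma$ be the normalization of the closure
of $\Sigma=\Sigma(M)$, and give $\partial=\overline\Sigma\setminus\Sigma$ the
reduced structure. The quotient $F$ of the torsor of frames by $B'$ is smooth and
proper over $\Sigma$. Embed it as the complement of a divisor in a smooth variety
$\overline F$ which is proper over $\overline\Sigma$.

The frames form a $B'$-torsor on $F$, and the induced $T'$-torsor extends to
$\overline F$. Cover $\overline F$ by finitely many affine open sets on which
this extension is trivial. Their intersections with $F$ are affine, so the
$B'$-torsor has sections there. Relative to the pull-back of $\cP_M$ modulo
torsion, these sections and their inverses have poles of order at most some $c$
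along $\overline F\setminus F$.

Now cover $S'$ by finitely many \'etale neighbourhoods $Z'\leftarrow W\to M$. Let
$S'_W$ be the normalization of $S'\times_{Z'}W$. Since $S$ is open in
$\Sigma(Z')$, $S'_W$ is \'etale over $\overline\Sigma$. The inverse image of
$\partial$ is therefore reduced. It lies in $(u=0)$, so $u$ belongs to the
pull-back of the ideal of $\partial$.

The reduction $P^uT'$ defines a morphism from $S'_W\cap(u\neq0)$ to
$\overline F$. Let $G_W$ be the closure of its graph. By \cite{RG}, we can choose
$\tS$, with $\tS$ smooth and $\tD$ snc, so that the strict transform of every
$G_W$ is flat over $\tS$. This strict transform is then quasi-finite, proper and
birational over the normal variety $\tS\times_{Z'}W$, so it is isomorphic to the
latter. Thus $\tS\times_{Z'}W$ maps to $\overline F$, and $u$ is divisible by the
pull-back of a local equation of $\overline F\setminus F$. The pull-backs of the
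chosen sections satisfy \eqref{eq:bounded}.
\end{proof}

\subsection{The contradiction}
Let $\pi:\tS\to\oS$ be the projection. Write $g_\alpha=f_\alpha t_\alpha$, where
$f_\alpha$ is a section of $P^u$ and $t_\alpha$ takes values in $T'$. Put
$n_{\alpha\beta}=f_\alpha^{-1}f_\beta$. Then
$$
g_\alpha^{-1}g_\beta=(t_\alpha^{-1}n_{\alpha\beta}t_\alpha)\,
(t_\alpha^{-1}t_\beta).
$$
By \eqref{eq:bounded}, the entries of this matrix and of its inverse become
regular on multiplication by $u^{2c}$. Any fixed regular function on $B'$ is a
polynomial in these entries. Using \eqref{eq:equiv}, and increasing $c$, we find
that
\begin{equation}\label{eq:reg}
u^c\chi_i(t_\alpha^{-1}t_\beta),\qquad u^c\psi_j(t_\alpha^{-1}t_\beta),\qquad
u^c\chi_i(t_\alpha)^{-1}\xi_i(n_{\alpha\beta})
\end{equation}
are regular on $\tS_\alpha\times_\tS\tS_\beta$.

For each irreducible component $K$ of $\tD$, choose an index $\alpha$ and a prime
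divisor $K'$ of $\tS_\alpha$ over $K$. For a character $\chi$ of $T'$, set
$$
\Delta(\chi)=-\sum_K\ord_{K'}\chi(t_\alpha)\cdot K .
$$
This divisor is additive in $\chi$. By \eqref{eq:reg}, after increasing $c$, the
cocycle $\xi_i(n_{\alpha\beta})$ takes values in $\cO(\Delta(\chi_i)+c\pi^*D)$.
Hence, for every $i\in J$,
\begin{equation}\label{eq:eta}
\eta\ \text{ is the restriction of a class in }\
H^1\bigl(\tS,\cO(\Delta(\chi_i)+c\pi^*D)\bigr).
\end{equation}

Next, the functions $u^{-N}y_j$ are regular on $Z'$, locally over $\oS$. So their
jets are sections of $\Lambda$. In the frame $g_\alpha$, the coefficient of $y_j$
in the linear part of this jet is $u^{-N}\psi_j(t_\alpha)^{-1}$, because $B'^u$
is unitriangular on $\fm/\fm^2$. By \eqref{eq:bounded},
\begin{equation}\label{eq:psi}
\Delta(\psi_j)\geq(N-c)\,\pi^*D .
\end{equation}

Assume that $N>c$. If $J=\emptyset$, then \eqref{eq:relation} gives
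$\sum b_j\Delta(\psi_j)=0$, which contradicts \eqref{eq:psi}.

If $J\neq\emptyset$, then \eqref{eq:relation} and \eqref{eq:psi} give
$\sum a_i\Delta(\chi_i)\leq0$. For any divisor $\Delta$ supported on $\tD$,
differentiation maps $\cO(\Delta)$ to $\Omega^1(\log\tD)(\Delta)$. Apply it to
the classes in \eqref{eq:eta}, raise the $i$'th class to the power $a_i$, and
multiply them together with a nonzero regular $a$-form $\omega_{\mathsf B}$ on
$\mathsf B$. Since $\tD\leq\pi^*D$, we find that
$(d\eta)^a\wedge\omega_{\mathsf B}\in H^a(S,\omega_S)$ is the restriction of a
class in
$$
H^a\bigl(\tS,\omega_\tS((ac+1)\pi^*D)\bigr)
=H^a\bigl(\oS,\omega_\oS((ac+1)D)\bigr).
$$
The equality holds because $R\pi_*\omega_\tS=\omega_\oS$, for a proper birational
morphism of smooth varieties. Write
$\Theta=e_1\cdots e_a\,dt_1\wedge\dots\wedge dt_a\wedge\omega_{\mathsf B}$. Then
$H^a(S,\omega_S)=\IC[t,u^{-1}]\,\Theta$, and the group above is the submodule
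$u^{-ac-1}\IC[t]\,\Theta$. But
$$
(d\eta)^a\wedge\omega_{\mathsf B}=\pm\,a!\,N^au^{-N-1}\,\Theta .
$$
So $N\leq ac$. This proves Proposition \ref{prop:nec}, and completes the proof of
Theorem \ref{thm:main}.\qed

\section{Isolated singularities and stable maps}\label{sec:stable}

To show that a weighted cone is positive, it is enough to check that
$\fg_{<0}=0$, and that $\dim\fg_0$ is at most the dimension of some reductive
group of graded automorphisms.

\subsection{First examples}
Consider a central hyperplane arrangement whose equations span the linear forms.
No nonzero constant vector field is tangent to it. A linear map preserving each
hyperplane is diagonal in a basis chosen among the equations. So the arrangement
is positive.

\begin{proof}[Proof of Corollary \ref{cor:isol}]
An isolated singular point has no smooth factor, so quasihomogeneity is
necessary, by Theorem \ref{thm:main}. Conversely, let $h$ be a quasihomogeneous
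isolated singularity. By \cite{Sa}, we can assume that $h$ has weight $d$ and is
the sum of a nondegenerate quadratic form $q$, in variables of weight $d/2$, and
a polynomial in variables of weight $<d/2$. The partial derivatives $h_i$ form a
regular sequence. So $\fg$ is generated by the Euler field and the fields
$h_i\partial_j-h_j\partial_i$, which have weight $d-w_i-w_j\geq0$. Thus
$\fg_{<0}=0$, and $\fg_0$ is the Lie algebra of $\IG_m\cdot\mathrm{SO}(q)$.
\end{proof}

In Example \ref{ex:conics}, put $q=xz-y^2$. The surface is the cone over the two
conics $q=\pm z^2$, which meet in a single point, of type $A_7$. A linear map
preserving both conics preserves the double line $z^2$ in their pencil; so, up to
a scalar, it fixes $q$ and $z^2$. The identity component of the linear
automorphism group is therefore $\IG_m\times\IG_a$, where $\IG_a$ is generated by
$z\partial_y+2y\partial_x$. Hence the scalars form a maximal torus of $G$, and
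every positive grading is conjugate to a multiple of the standard one. The graded
automorphism group is not reductive, so the singularity is not positive.

\subsection{Stable germs}
We use Mather's theory of stable maps; see \cite{MN}. A stable multigerm from
$\IC^n$ to $\IC^{n+1}$ is the normalization of its image. So a hypersurface has a
singularity in $\cT_n$ at a point if and only if its normalization is smooth and
infinitesimally stable over that point, and the tangent vector fields span a
space of codimension $\leq n+1$ there. These are open conditions.

Up to a smooth factor, the image of a stable multigerm has an equation
$h_1(y^1)\cdots h_l(y^l)=0$ in separate sets of variables, where each $h_i$
defines the image of a minimal stable germ. The $y^i$-component of a tangent
vector field is a combination of fields tangent to $(h_i=0)$, with coefficients
that are functions of the other variables. So the product is positive if each
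$(h_i=0)$ is.

A minimal stable germ is either the inclusion of a point in a line, or is
obtained as follows. Let $f:(\IC^q,0)\to(\IC^{q+1},0)$ be a finite polynomial
germ with $df(0)=0$. Assume that it is weighted homogeneous, with positive
weights $w_i$ on the source and $d_j$ on the target. Put $R=\IC[x_1,\dots,x_q]$
and $Q=R/(f)$. There is a graded exact sequence
\begin{equation}\label{eq:T1}
0\to\fs\to R^q\oplus R^{(q+1)\times(q+1)}\to R^{q+1}\to T^1\to0,
\end{equation}
where the middle map is $(\xi,A)\mapsto df\cdot\xi-Af$, and the basis vectors
$\partial_i$ of $R^q$ and $e_j$ of $R^{q+1}$ have weights $-w_i$ and $-d_j$. Let
$p=\dim T^1$, and let the $g_l$ be a homogeneous basis of $(x)T^1$. The minimal
stable germ with local algebra $Q$ is
$$
F:\IC^{p-1}\to\IC^p,\qquad F(x,t)=\Bigl(f(x)+\sum t_lg_l(x),\,t\Bigr).
$$
If $T^1$ has only negative weights, then the image $Y$ of $F$ is a cone with
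positive weights. A reductive group $L_f$ of graded linear symmetries of $f$ acts
on $F$, if we choose the span of the $g_l$ invariant, and it acts faithfully on
the target.

Let $H_1$ be the first Koszul homology of $f$, and let $K$ be the kernel of
$df:Q^q\to Q^{q+1}$.

\begin{lemma}\label{lem:tor}
Suppose that $T^1$ has only negative weights, and let $\fg$ be the module of
vector fields tangent to $Y$. Then, in each weight $w$,
$$
\dim(\fg/\fm\fg)_w\leq\dim K_w+\dim(H_1^{q+1})_w\leq\dim\fs_w .
$$
\end{lemma}

\begin{proof}
Let $R'$ and $R''$ be the coordinate rings of the source and target of $F$. Let
$C$ be the cokernel of $dF$, which is also the cokernel of the injective map
$\partial F/\partial x:R'^q\to R'^{q+1}$. Stability says that the vector fields
on the target map onto $C$. The kernel consists of the liftable fields. It equals
$\fg$, since derivations lift to the normalization \cite{Se}. As $C/\fm C=T^1$
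has dimension $p$, we get $\fg/\fm\fg=\operatorname{Tor}_1^{R''}(C,\IC)$.

The groups $\operatorname{Tor}^{R''}_i(R',\IC)$ are the Koszul homology of $f$.
So there is an exact sequence $H_1^{q+1}\to\fg/\fm\fg\to K\to0$, which gives the
first inequality. For the second, $\fs$ maps onto $K$, and the kernel contains
$\{(0,A):Af=0\}$, which maps onto $H_1^{q+1}$.
\end{proof}

The lemma reduces positivity to a count of monomials. Let $n(t)$ be the number of
monomials in $x$ of weight $t$, and let $n^-(t)$ be the number of weight $<t$.
Set
\begin{align*}
\epsilon_-&=\sum_jn^-(d_j)-\sum_in^-(w_i)-\sum_{j,k}n^-(d_j-d_k),\\
\epsilon_0&=\sum_in(w_i)+\sum_{j,k}n(d_j-d_k)-\sum_jn(d_j).
\end{align*}
By \eqref{eq:T1}, $\epsilon_-=\dim T^1_{<0}-\dim\fs_{<0}$. If $\epsilon_-=p$,
then $T^1$ has only negative weights, $\fs_{<0}=0$ and $\dim\fs_0=\epsilon_0$.
Therefore \emph{$Y$ is positive if $\epsilon_-=p$ and $\epsilon_0=\dim L_f$.}

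\begin{proof}[Proof of Theorem \ref{thm:stable}]
By Mather's classification \cite{Ma1} (see \cite[\S3.1]{Ri} for the list over
$\IC$, with the codimensions $p-1$), there are finitely many minimal stable germs
with $p-1\leq14$. Apart from the immersion, each comes from one of the two series
\begin{equation}\label{eq:series}
(xy,x^a,y^b),\qquad(xy,x^a+y^b,0),\qquad 2\leq a\leq b,\ \ b\geq3,
\end{equation}
or from a line of the following table.

\begin{center}
\footnotesize
\renewcommand{\arraystretch}{1.25}
\setlength{\tabcolsep}{3pt}
\begin{tabular}{l|c|c|c|c}
$f$ & $w$ & $d$ & $\epsilon_-=p$ & $\epsilon_0$\\\hline
$x^{k+1},\,0$ & $1$ & $k+1,k+2$ & $2k+1$ & $1+3-2$\\
$x^2,xy,y^2$ & $1,1$ & $2,2,2$ & $9-2-0=7$ & $4+9-9$\\
$x^2,y^2,0$ & $1,1$ & $2,2,3$ & $12-2-2=8$ & $4+9-10$\\
$x^2,xy^2,y^3$ & $4,3$ & $8,10,9$ & $18-3-3=12$ & $2+3-3$\\
$x^2,y^3,0$ & $4,3$ & $8,9,11$ & $19-3-3=13$ & $2+4-3$\\
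$x^2+y^3,xy^2,y^4$ & $3,2$ & $6,7,8$ & $20-3-3=14$ & $2+4-5$\\
$x^2+y^3,xy^2,0$ & $3,2$ & $6,7,9$ & $22-3-4=15$ & $2+5-5$\\
$x^2,xy^2,y^4$ & $5,3$ & $10,11,12$ & $21-3-3=15$ & $2+3-3$\\
$x^2+y^2+z^2,xy,xz,yz$ & $1,1,1$ & $2,2,2,2$ & $16-3-0=13$ & $9+16-24$\\
$x^2,y^2,z^2,xy+xz$ & $4,3,3$ & $8,6,6,7$ & $24-5-5=14$ & $5+6-9$\\
$x^2-y^2+z^3,xy,xz,yz$ & $3,3,2$ & $6,6,5,5$ & $24-5-4=15$ & $5+8-12$\\
$x^2+yz,xz,y^2,z^2$ & $6,5,7$ & $12,13,10,14$ & $27-6-6=15$ & $3+4-5$
\end{tabular}
\end{center}

\smallskip\noindent
In the second line, take $L_f=\GL_2$. In the others, take the torus of diagonal
symmetries of $f$, which includes the rescaling of a zero component. In every
line, $\epsilon_-=p$ and $\epsilon_0=\dim L_f$.

For the series \eqref{eq:series}, take $w=(b,a)$, and $d=(a+b,ab,ab)$ or
$(a+b,ab,ab+1)$, respectively. In both cases the torus $L_f$ has dimension $2$.
Using the columns of $df$, we see that $T^1$ is spanned by $e_1$, $Qe_2$ and
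$Qe_3$. In the first series, $Q$ has only weights $<ab$. In the second, the only
exception is the socle $x^a$, of weight $ab$; and $x^ae_2=0$ in $T^1$, by the
relation $x\,\partial f/\partial x=0$. So $T^1$ has only negative weights.

An element $\alpha\partial_x+\beta\partial_y$ of $K$ satisfies $y\alpha+x\beta=0$
in $Q$. Hence $\alpha\in(x,y^{b-1})$ and $\beta\in(y,x^{a-1})$. The fields
$y^{b-1}\partial_x$ and $x^{a-1}\partial_y$ have weight $ab-a-b>0$, so
$K_{\leq0}$ lies in the span of $x\partial_x$ and $y\partial_y$. In the first
series, all syzygies of $f$ have weight $>ab$, so $H_1^3$ has positive weights.
In the second, $K_{\leq0}$ is spanned by the Euler field, and $H_1$ is a copy of
$Q$ generated in weight $ab+1$; so $(H_1^3)_{\leq0}$ has dimension $1$ and weight
$0$. In both cases, Lemma \ref{lem:tor} gives $\fg_{<0}=0$ and $\dim\fg_0\leq2$.
Thus $\cT_n$ is tame for $n\leq14$, by Theorem \ref{thm:main}.

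Finally, let $f$ consist of three general quadrics and a general cubic in three
variables. Then $Q$ has Hilbert function $(1,3,3)$, $\dim K=1+9$, and
$p=28-21+10=17$. Nets of conics form a variety of dimension
$9>\dim\mathrm{PGL}_3$, so infinitely many algebras $Q$ occur. The image of $F$
determines $Q$, as the fibre of its normalization. For $n\geq16$, therefore,
$\cT_n$ has infinitely many members of dimension $17$, and is not tame.
\end{proof}

\end{document}
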